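\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\db}{\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Optimal H\"older Exponent in Nirenberg's Theorem for Planar Fully Nonlinear Elliptic Equations with Ellipticity Ratio Close to One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper is about the best exponent in Nirenberg's interior $C^{2,\alpha}$ estimate for uniformly elliptic equations $F(D^2u)=0$ in the plane, with $F$ neither convex nor smooth. We prove that there is an absolute constant $K_0>1$ such that, for every ellipticity ratio $1<K\le K_0$, the best exponent is
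\[
\alpha_K=\frac{\arctan\sqrt{3K}}{\arctan\sqrt{K/3}}-1 ,
\]
and that the estimate holds at this exponent. The extremal solution is homogeneous, and its operator is the median of three linear operators. Up to rotations and multiples, it is the only possible nonzero blow-up at the critical exponent. The same example shows, for every $K>1$, that no exponent above $\alpha_K$ is possible.

The equation is rewritten as a linear first-order system, with the Hessian as the independent variable. Weighted $L^2$ estimates for this system then show that a suitable flux is almost monotone across dyadic scales.
\end{abstract}

\section{Introduction}

We study the interior regularity of viscosity solutions of the following fully nonlinear PDE in two variables:
\begin{equation}\label{pde}
F(D^2u)=0\quad\text{in } B_1 .
\end{equation}
Here $B_1\subset\R^2$ is the unit disc, and $F$ is a function on symmetric $2\times2$ matrices with $F(0)=0$ and
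\begin{equation}\label{ell}
\lambda\tr N\le F(M+N)-F(M)\le\Lambda\tr N\quad\text{for all $M$ and all } N\ge0,
\end{equation}
where $0<\lambda<\Lambda$. Neither convexity nor differentiability of $F$ is required. We write
\[
K=\Lambda/\lambda,\qquad k=(K-1)/(K+1).
\]

Equations of this generality include the Isaacs equations of stochastic games. Nirenberg \cite{N} proved that in the plane their solutions are $C^{2,\alpha}$ for some $\alpha=\alpha(K)>0$. The corresponding statement is false in dimension five \cite{NTV}. To our knowledge, the best exponent in Nirenberg's theorem has not been determined for any $K>1$.

The explicit exponents in the literature come from two larger classes of equations. First, each derivative of $u$ solves a linear equation in non-divergence form with measurable coefficients. For such equations, Morrey's argument \cite{M} shows that gradients are H\"older continuous with exponent $1/K$. This was improved by Baernstein and Kovalev \cite{BK}, who also conjectured the best linear exponent, and then by Hou and Zhu \cite{HoZ}. Goffi \cite{G} used the linear theory to obtain explicit exponents for \eqref{pde}. Second, the complex gradient of $u$ solves an autonomous Beltrami equation. Exponents above $1/K$ for that class are due to Astala, Clop, Faraco, J\"a\"askel\"ainen and Koski \cite{A2}, and the sharp one was recently found by Huang and Zhu \cite{HuZ}.

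In this paper we prove that, for $1<K\le K_0$, the best exponent for \eqref{pde} is
\begin{equation}\label{alpha}
\alpha_K=\frac{\arctan\sqrt{3K}}{\arctan\sqrt{K/3}}-1
=1-\frac{3\sqrt3}{2\pi}\,k+O(k^2),\qquad \frac{3\sqrt3}{2\pi}=0.826\ldots
\end{equation}
The estimate holds with $\alpha=\alpha_K$ itself, and we classify the blow-ups at this exponent. The example showing that $\alpha_K$ cannot be exceeded works for all $K>1$. The positive result is proved only for $K\le K_0$. We have not computed $K_0$, and we do not know whether \eqref{alpha} remains the best exponent for large $K$.

Neither of the two larger classes can give \eqref{alpha} for small $k$. The Gilbarg--Serrin function $r^{1+b}\cos2\theta$, with $(Kb+1)(1+b)=4$, solves a linear equation of ratio $K$, and $b=1-k+O(k^2)$. For autonomous Beltrami equations, an example in \cite{A1} limits the exponent to $3/(2K+1)=1-\frac43k+O(k^2)$.

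Our starting point is the classical hodograph transformation. With the traceless part of $D^2u$ as the independent variable, \eqref{pde} becomes a linear first-order system whose coefficient is the gradient of a $k$-Lipschitz function $G$. We test this system against an explicit adjoint solution of the extremal equation. The leading term of the resulting identity has a sign, and its weight plays the role of the transport density in the Monge--Kantorovich problem \cite{EG}. The main difficulty is that this weight vanishes on six rays, so that the usual $L^2$ theory does not control the remainder. We control it by the Jacobian identity behind the planar Miranda--Talenti estimate \cite{T}, used with weights that depend on the solution and on its mirror image. Extremal solutions built from sectors, with exponents given by arctangents, go back to the work of Piccinini and Spagnolo \cite{PS} on equations in divergence form.

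The paper is arranged in the following way. Section 2 derives the first-order system, and section 3 constructs the extremal solution and its adjoint. Section 4 contains the weighted estimates. They are used in section 5 to bound solutions of the system from below. The main theorems are in section 6.

We identify $\R^2$ with $\C$ and write $p\cdot q=\Re(p\bar q)$. The disc of radius $r$ about the origin is $B_r$. Integrals with no differential shown are taken with respect to area. From section 4 on, $C$ and $c$ are positive absolute constants unless a dependence is indicated.

\section{The First-Order System}

\subsection{Known results}
Nirenberg's theorem \cite{N} (see also \cite[Chapter 4]{FR}) is used only in the following form: a bounded viscosity solution of \eqref{pde} is of class $C^2$, and
\begin{equation}\label{nir}
\|u\|_{C^2(B_{3/4})}\le C(K)\|u\|_{L^\infty(B_1)},
\end{equation}
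where $C(K)$ is nondecreasing in $K$.

A map $f\in W^{1,2}_{\rm loc}$ is $Q$-quasiregular if $|f_{\bar z}|\le\frac{Q-1}{Q+1}|f_z|$ a.e. We need three standard facts, see \cite{AIM}.
\begin{itemize}
\item[(Q1)] Such a map is locally H\"older continuous with exponent $1/Q$. On compact subsets, its H\"older and $W^{1,2}$ norms are bounded by a constant times its $L^2$ norm.
\item[(Q2)] (Stoilow, Mori) On $B_1$ we have $f=h\circ q$. Here $h$ is holomorphic, and $q$ is a $Q$-quasiconformal map of $B_1$ onto itself with $q(0)=0$ and $|q(z)|\le16|z|^{1/Q}$.
\item[(Q3)] The inverse of a quasiconformal map is quasiconformal. Both maps preserve null sets and are differentiable a.e.\ with positive Jacobian.
\end{itemize}

\subsection{The system in the hodograph plane}
For a symmetric matrix $M$, let
\[
g(M)=\tfrac12(M_{11}+M_{22}),\qquad \xi(M)=M_{12}+\tfrac i2(M_{11}-M_{22}).
\]
The eigenvalues of $M$ are $g\pm|\xi|$. For $M=D^2u$ we have $g=2u_{z\bar z}$ and $\xi=2iu_{zz}$.

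\begin{lem}\label{lem:sys}
There is a $k$-Lipschitz function $G:\C\to\R$ such that $F(M)=0$ if and only if $g(M)=G(\xi(M))$. If $u$ solves \eqref{pde}, then $\xi=\xi(D^2u)$ is $\frac1{1-k}$-quasiregular, and
\begin{equation}\label{forms}
d\xi\wedge dz+i\,d(G\circ\xi)\wedge d\bar z=0\quad\text{a.e.}
\end{equation}
\end{lem}
\begin{proof}
For fixed $\xi$, the function $F$ is an increasing bijection of $g\in\R$. This defines $G$. Suppose $F(M)=F(M')$, and write $N=M-M'=N^+-N^-$. Since $M'+N^+=M+N^-$, \eqref{ell} gives $\lambda\tr N^\pm\le\Lambda\tr N^\mp$. This means $|g(N)|\le k|\xi(N)|$.

It follows that $v_z$ is $K$-quasiregular for each difference quotient $v$ of $u$. By (Q1), $u\in W^{3,2}_{\rm loc}$. Hence $\xi_{\bar z}=ig_z$, which is \eqref{forms}. Finally, $2|\xi_{\bar z}|=|\nabla g|\le k(|\xi_z|+|\xi_{\bar z}|)$.
\end{proof}

We now regard $\xi=X+iY=re^{i\theta}=e^{t+i\theta}$ as the independent variable. Let $[p,q]=p_Xq_Y-p_Yq_X$ and $\db=\frac12(\partial_X+i\partial_Y)$, and define
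\begin{equation}\label{L}
\cL_Gz:=[\xi,z]+i[G,\bar z]=-2i\,\db z+i[G,\bar z].
\end{equation}
By \eqref{forms} and (Q3), every local inverse $z(\xi)$ of $\xi(D^2u)$ satisfies $\cL_Gz=0$. This system is linear over $\R$. Its $W^{1,2}_{\rm loc}$ solutions satisfy $2|z_{\bar\xi}|\le k(|z_\xi|+|z_{\bar\xi}|)$, so they are $\frac1{1-k}$-quasiregular.

For locally bounded $z,\zeta\in W^{1,2}_{\rm loc}$, introduce the real one-form
\[
\Theta_G(z,\zeta)=\Im(z\zeta\,d\xi)+(z\cdot\zeta)\,dG .
\]
The product rule gives the Green identity
\begin{equation}\label{green}
d\Theta_G(z,\zeta)=-\Im\big(\zeta\,\cL_Gz+z\,\cL_G\zeta\big)\,dX\wedge dY
\end{equation}
in the sense of distributions.

Rotations act on complex functions $z$ and on real functions $G$ by
\[
(R_\phi z)(\xi)=e^{i\phi}z(e^{2i\phi}\xi),\qquad G^\phi(\xi)=G(e^{2i\phi}\xi).
\]
We have $\cL_{G^\phi}R_\phi z=e^{-i\phi}(\cL_Gz)(e^{2i\phi}\,\cdot)$. The form $\Theta_{G^\phi}(R_\phi z,R_\phi\zeta)$ is the pull-back of $\Theta_G(z,\zeta)$ under $\xi\mapsto e^{2i\phi}\xi$.

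\begin{rem}
Lemma \ref{lem:sys} and (Q1) already give the exponent $1-k=2/(K+1)$ for every $K$. This argument uses the size of $\nabla G$, but not the fact that it is a gradient.
\end{rem}

\section{The Extremal Equation}
In this section $K>1$ is arbitrary. We construct the extremal solution, together with a second homogeneous solution that will serve as a test function.

\subsection{Two homogeneous solutions}
Let $\kappa=\sqrt{1-k^2}=2\sqrt K/(K+1)$ and
\[
\theta_1=\arctan(\kappa/\sqrt3),\qquad\theta_2=\arctan\sqrt{K/3},\qquad\nu=\theta_2/\theta_1 .
\]
Then $\theta_1<\pi/6<\theta_2$, and the addition formula for the tangent gives $\theta_1+\theta_2=\arctan\sqrt{3K}$. Thus $\nu=1/\alpha_K>1$.

Let $\rho=e^{i\pi/3}$ and $\Sigma=\{|\arg\xi|\le\pi/6\}$. The six rays that bound the sectors $\rho^j\Sigma$ are called \emph{ridges}. We denote by $a=a(\theta)$ the angular distance to the nearest ridge. Define
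\[
G_0=-kY\ \text{ on }\Sigma,\qquad G_0(\rho\xi)=-G_0(\xi).
\]
This function is continuous, and $e:=\nabla G_0/k$ is a constant unit vector on each sector. In particular, $G_0$ is $k$-Lipschitz.

On $\Sigma$, put $\omega=X+i\kappa Y$. For $z=x+iy$, put $\psi(z)=x+i\sqrt Ky$. On $\Sigma$ we have
\[
\cL_{G_0}z=x_Y+(1+k)y_X+i\big(y_Y-(1-k)x_X\big),
\]
and therefore
\begin{equation}\label{CR}
2\,\partial_{\bar\omega}\psi(z)=-\frac{\Im\cL_{G_0}z}{1-k}+\frac i\kappa\Re\cL_{G_0}z .
\end{equation}
Define $z_0$ and $\zeta_0$ by
\[
\psi(z_0)=\omega^\nu,\quad\psi(\zeta_0)=\omega^{-1-\nu}\ \text{ on }\Sigma,\qquad
z_0(\rho\xi)=\rho z_0(\xi),\quad\zeta_0(\rho\xi)=\rho^{-2}\zeta_0(\xi).
\]

\begin{lem}\label{lem:hom}
The functions $z_0$ and $\zeta_0$ are locally Lipschitz in $\C\setminus\{0\}$, and $\cL_{G_0}z_0=\cL_{G_0}\zeta_0=0$. The map $z_0$ is a homeomorphism of $\C$ that takes each sector onto itself. Moreover,
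\begin{equation}\label{refl}
z_0(\bar\xi)=\overline{z_0(\xi)},\qquad\zeta_0(\bar\xi)=\overline{\zeta_0(\xi)},\qquad G_0(\bar\xi)=-G_0(\xi),
\end{equation}
and all three functions are invariant under the rotation with $\phi=2\pi/3$.
\end{lem}
\begin{proof}
On the rays $\arg\xi=\pm\pi/6$ we have $\arg\omega=\pm\theta_1$. There $\arg\psi(z_0)=\pm\theta_2$ and $\arg\psi(\zeta_0)=\mp(\theta_1+\theta_2)$. Hence $\arg z_0=\pm\pi/6$ and $\arg\zeta_0=\mp\pi/3$, and the moduli on the two rays agree. So the extensions are continuous.

The equations hold on $\Sigma$ by \eqref{CR}. If $z(\rho\xi)=\pm\rho z(\xi)$, then $(\cL_{G_0}z)(\rho\xi)=\pm\rho^2\cL_{G_0}z(\xi)$, because $-\bar\rho=\rho^2$. Since $\rho^{-2}=-\rho$, both equations hold on every sector. On $\Sigma$, the map $z_0$ is a composition of two linear maps and a power, each a homeomorphism between sectors. The symmetries follow from the definitions.
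\end{proof}

\begin{thm}[Upper bound for the exponent]\label{thm:ex}
Let $K>1$ and $\alpha=\alpha_K$. The operator $F_0(M)=g(M)-G_0(\xi(M))$ satisfies \eqref{ell} with $\Lambda/\lambda=K$. Define
\[
U(z)=\frac{\Im\,(x+i\sqrt Ky)^{2+\alpha}}{(2+\alpha)(1+\alpha)\sqrt K}\ \text{ for } z\in\Sigma,\qquad U(\rho z)=-U(z).
\]
Then $U\in C^2(\R^2)$ and $F_0(D^2U)=0$, but $D^2U$ is not H\"older continuous at the origin with any exponent greater than $\alpha_K$.
\end{thm}
\begin{proof}
If $N\ge0$, then $|\xi(N)|\le g(N)=\frac12\tr N$. This gives \eqref{ell} with $\lambda=(1-k)/2$ and $\Lambda=(1+k)/2$.

On $\Sigma$ we have $U_{xy}=\Re\psi(z)^\alpha$, $U_{xx}=K^{-1/2}\Im\psi(z)^\alpha$ and $U_{yy}=-KU_{xx}$. So $\xi(D^2U)=X+iY$ satisfies $X+i\kappa Y=\psi(z)^\alpha$, and $g(D^2U)=-kY$. In other words,
\[
\xi(D^2U)=z_0^{-1},\qquad g(D^2U)=G_0\circ z_0^{-1}.
\]
Under $z\mapsto\rho z$, the function $\xi(D^2U)$ is multiplied by $-\rho^{-2}=\rho$, and $g(D^2U)$ changes sign. So these formulas hold on every sector, and the piecewise Hessian is continuous. Euler's relation for homogeneous functions then shows that $\nabla U$ and $U$ are continuous. Hence $U$ is a $C^2$ solution. Its Hessian is nonzero and homogeneous of degree $\alpha$.
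\end{proof}

\begin{rem}
The function $G_0$ is the median of the linear functions $-k\Im(\rho^{2j}\xi)$, $j=0,1,2$. Hence, up to a positive factor, $F_0(D^2u)$ is the median of $Ku_{xx}+u_{yy}$ and its rotations by $\pm\pi/3$.
\end{rem}

\subsection{A nonnegative weight}
Let $\varpi=e_1\,dY-e_2\,dX$, so that $dv\wedge\varpi=(e\cdot\nabla v)\,dX\wedge dY$.

\begin{lem}\label{lem:mu}
There are continuous real functions $\mu$ and $\Pi$ on $\C\setminus\{0\}$, smooth on each closed sector and homogeneous of degrees $-2$ and $-1$, such that
\begin{equation}\label{decomp}
z_0\cdot d\zeta_0=d\Pi-\mu\,\varpi,\qquad c\,a\,r^{-2}\le\mu\le C\,a\,r^{-2},\qquad\Pi(\bar\xi)=\Pi(\xi).
\end{equation}
The constants $c$ and $C$ are uniform for bounded $K$.
\end{lem}
\begin{proof}
For holomorphic functions $f_1,f_2$ of $\omega$, we have
\[
[\Re f_1,\Re f_2]=[\Im f_1,\Im f_2]=\kappa\Im\big(f_1'\,\overline{f_2'}\big).
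\]
So $d(z_0\cdot d\zeta_0)=-p\,dX\wedge dY$ on $\Sigma$, where
\[
p=\kappa(1+K^{-1})\,\nu(1+\nu)\,|\omega|^{-3}\sin\big((2\nu+1)\arg\omega\big).
\]
The function $p$ is odd in $Y$. It is positive for $0<Y\le X/\sqrt3$, since $(2\nu+1)\theta_1=\theta_2+\arctan\sqrt{3K}<\pi$. Define
\[
\mu(X,Y)=\int_Y^{X/\sqrt3}p(X,Y')\,dY'\ \text{ on }\Sigma,\qquad\mu(\rho\xi)=\mu(\xi).
\]
Then $\mu$ is even in $Y$, is positive off the ridges, and vanishes exactly to first order on them. This gives the two bounds. They are uniform because the formulas remain regular at $K=1$.

On $\Sigma$ we have $\varpi=dX$ and $d(\mu\,dX)=p\,dX\wedge dY$. So $\beta=z_0\cdot d\zeta_0+\mu\varpi$ is closed on $\Sigma$. It changes sign under $\xi\mapsto\rho\xi$, so it is closed on every sector. A dilation by a factor $b$ multiplies $\beta$ by $b^{-1}$. By Cartan's formula, $\beta=d\Pi$ on each sector, with
\[
\Pi=-\beta(r\partial_r)=(1+\nu)\,z_0\cdot\zeta_0-\mu\,\varpi(r\partial_r).
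\]
This function is continuous because $\mu=0$ on the ridges. It is even in $Y$ by \eqref{refl}.
\end{proof}

\section{Weighted A Priori Estimates}
From now on $0<k\le k_0$, where $k_0$ is an absolute constant that will be decreased finitely many times. As $k\to0$, we have $\nu\to1$, $z_0\to\xi$ and $\zeta_0\to\xi^{-2}$. So we may assume that $k\le1/9$, that $\nu\le9/8$, and that $|z_0|\ge3/4$ for $r\ge1$. On a fixed annulus, the functions $z_0,\zeta_0,\Pi$ and their sectorwise derivatives are bounded uniformly in $k$.

Let $G$ be $k$-Lipschitz with $G(0)=0$. We measure its deviation from $G_0$ by
\[
\gamma=G-G_0,\qquad s=k-e\cdot\nabla G=-e\cdot\nabla\gamma .
\]
These functions satisfy
\begin{equation}\label{slack}
0\le s\le2k,\qquad 2ks=|\nabla\gamma|^2+k^2-|\nabla G|^2\ge|\nabla\gamma|^2 .
\end{equation}

\subsection{Estimates in the whole plane}
Define
\[
\|v\|_*^2=\iint\frac{|v|^2}{r^2}e^{-|t|}\,dt\,d\theta,\qquad
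\|v\|_\circ^2=\iint\frac{|v|^2}{r^2}e^{-|t|/2}\,dt\,d\theta,\qquad
\cD(G)=\iint a\,s\,e^{-|t|/2}\,dt\,d\theta .
\]
Note that $\|z_0\|_*\le C$ and $\cD(G)\le Ck$.

\begin{lem}\label{lem:gamma}
We have $\|\gamma\|_\circ^2\le Ck\,\cD(G)$.
\end{lem}
\begin{proof}
The function $v=\gamma/r$ is bounded and satisfies $v_t+v=\partial_r\gamma$. Hence
\[
v(t,\theta)=\int_0^\infty e^{-t'}(\partial_r\gamma)(t-t',\theta)\,dt'.
\]
Translation by $t'$ has norm at most $e^{t'/4}$ on $L^2(e^{-|t|/2}dt)$. So for a.e.\ $\theta$, the norm of $v$ in this space is at most $\frac43$ times that of $\nabla\gamma$.

Next, let $L=\pi/6$ and $f\in H^1(0,L)$. Integrating $(a(L-a)f^2)'$ gives
\[
\int_0^Lf^2\,da\le C\int_0^La\,(f^2+f'^2)\,da.
\]
Apply this to $v$ in the angular variable on each half-sector, and use $|v_\theta|\le|\nabla\gamma|$. We obtain $\|\gamma\|_\circ^2\le C\iint a|\nabla\gamma|^2e^{-|t|/2}\,dt\,d\theta$. The lemma follows from \eqref{slack}.
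\end{proof}

The size and the orientation of a solution will be read off from the number
\[
\ell(z)=\int_{1<r<2}z\,\bar\xi\ \Big/\int_{1<r<2}z_0\,\bar\xi .
\]
The denominator is real and bounded below by a positive constant. We have $\ell(z_0)=1$ and $\ell(R_\phi z)=e^{3i\phi}\ell(z)$.

\begin{lem}\label{lem:glob}
Let $z\in W^{1,2}_{\rm loc}(\C\setminus\{0\})$ satisfy $\|z\|_*<\infty$ and $\ell(z)=A\ge0$. Then
\[
\|z-Az_0\|_*\le C\big(A\|\gamma\|_\circ+\|r\,\cL_Gz\|_*\big).
\]
\end{lem}
\begin{proof}
The function $w=z-Az_0$ satisfies $\ell(w)=0$ and
\[
2\,\db w=[G,\bar w]+A[\gamma,\bar z_0]+i\,\cL_Gz .
\]
Both brackets are divergences:
\[
[G,\bar w]=(G_X\bar w)_Y-(G_Y\bar w)_X,\qquad[\gamma,\bar z_0]=(\gamma\,\partial_Y\bar z_0)_X-(\gamma\,\partial_X\bar z_0)_Y .
\]
Let $v=w/\xi$. Since $(\partial_t+i\partial_\theta)v=2e^{-2i\theta}\db w$, we get
\[
(\partial_t+i\partial_\theta)v=\partial_tf_1+\partial_\theta f_2+f_3,\qquad
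|f_j|\le C\big(k|v|+Ar^{\nu-2}|\gamma|+|\cL_Gz|\big).
\]

Expand in Fourier series in $\theta$, and put $y_n=v_n-f_{1,n}$. Then
\[
y_n'-ny_n=nf_{1,n}+inf_{2,n}+f_{3,n}.
\]
We work in $L^2(e^{-|t|}dt)$. For $n\ne0$, the function $e^{nt}$ is not in this space. So $y_n$ is the convolution of the right-hand side with a one-sided exponential of rate $|n|$, and this convolution has norm at most $(|n|-\frac12)^{-1}$. For $n=0$, Hardy's inequality bounds $y_0-y_0(0)$ in terms of $f_{3,0}$. The condition $\ell(w)=0$ reads $\int_0^{\log2}e^{4t}v_0\,dt=0$, and so it bounds $y_0(0)$ in terms of $f_{1,0}$ and $f_{3,0}$.

Summing over $n$ and using $0<2(\nu-1)\le\frac12$, we find
\[
\|w\|_*\le C\big(k\|w\|_*+A\|\gamma\|_\circ+\|r\cL_Gz\|_*\big).
\]
The first term on the right is absorbed when $k_0$ is small.
\end{proof}

\subsection{An estimate across the ridges}
Fix a smooth radial function $\chi$, nondecreasing in $r$, with $\chi=0$ for $r\le1$ and $\chi=1$ for $r\ge2$. Let $\chi_0(\xi)=\chi(\xi)-\chi(\xi/2)$. Then $\chi_0\ge0$, its support lies in $\{1\le r\le4\}$, and $\sum_{j\in\mathbb Z}\chi_0(2^j\xi)=1$ for $\xi\neq0$.

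Let $\Omega=\{1/2<r<8\}$. We consider functions $z$ such that
\begin{equation}\label{setting}
z=z_0+w\in W^{1,2}(\Omega),\qquad\cL_Gz=0\ \text{ and }\ |w|\le1\ \text{ in }\Omega,
\end{equation}
and we write
\[
\delta=\|w\|_{L^2(\Omega)}+\|\gamma\|_{L^2(\Omega)},\qquad D=\int_\Omega a\,s .
\]

\begin{lem}\label{lem:ridge}
If \eqref{setting} holds, then
\[
\Big|\int\chi_0\;w\cdot[\gamma,\zeta_0]\Big|\le C\big(\sqrt k\,D+\delta^2\big).
\]
\end{lem}
\begin{proof}
Write $\chi_0$ as a sum of six smooth functions, each supported within angle $\pi/5$ of one ridge. It suffices to treat one of them. After a rotation, which we suppress in the notation, its ridge is the positive real axis. Choose a smooth cut-off function $0\le\eta\le1$ that is even in $Y$, equals one on the support of this piece, and is supported in $\Omega\cap\{|\theta|<\pi/4\}$. On $\supp\eta$, the distances $|Y|$ and $a$ are comparable, and
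\[
G_0=\pm\tfrac k2\big(X-\sqrt3\,|Y|\big).
\]
All integrands below vanish outside $\supp\eta$. Put
\[
W=\eta w,\qquad W^\dagger(X,Y)=i\,\overline{W(X,-Y)},\qquad H=\cL_{G_0}W .
\]
Since $\cL_Gw=-i[\gamma,\bar z_0]$, we have
\begin{equation}\label{H}
\cL_GW=-i\eta[\gamma,\bar z_0]+O(|w|),\qquad H=\cL_GW-i[\gamma,\overline W].
\end{equation}
We estimate the following finite quantities together:
\begin{gather*}
E_1=\int|Y||\nabla W|^2,\qquad E_2=\int|W||\nabla W|^2,\qquad E_3=\int|W^\dagger||\nabla W|^2,\\
B=\int_\R|W(X,0)|^2\,dX,\qquad T=\int\big(|W|+|W^\dagger|\big)s,\qquad R=\max\Big|\int_{\pm Y>0}VH_j\Big| .
\end{gather*}
The maximum is over the two half-planes, the two real components $H_j$ of $H$, and the four real components $V$ of $W$ and $W^\dagger$. We will use the identity
\begin{equation}\label{ibp}
\int_{\pm Y>0}v\,\partial_X\tilde v=\int_{\pm Y>0}Y\,[v,\tilde v],
\end{equation}
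valid for $W^{1,2}$ functions when $v$ has bounded support. It follows by integration by parts and density.

\emph{Step 1: bounds for $E_2$ and $E_3$.} Let $J=[\Re W,\Im W]$, so that $|\nabla W|^2=2J+4|\db W|^2$. By \eqref{L}, $2|\db W|\le k|\nabla W|+|\cL_GW|$. Together with \eqref{slack} and \eqref{H}, this gives
\begin{equation}\label{jac}
|\nabla W|^2\le4J+C\big(ks+|w|^2\big).
\end{equation}
Since $W$ is bounded and compactly supported, $\int|W|J=0$. By reflection, $\int|W||\nabla W^\dagger|^2=E_3$, and therefore
\[
\int|W^\dagger|J=-\int\Re W\,\big[|W^\dagger|,\Im W\big]\le E_2^{1/2}E_3^{1/2}.
\]
Multiply \eqref{jac} first by $|W|$ and then by $|W^\dagger|$, and integrate. Using $|W|\le1$, we obtain
\begin{equation}\label{s1}
E_2+E_3\le C(kT+\delta^2).
\end{equation}

\emph{Step 2: a bound for $T$.} Let $m=(|W|-\sqrt k\,|Y|)_+$. Integrating $\partial_Y(m^2)$ over the upper half-plane gives
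\[
2\sqrt k\int_{Y>0}m=B+2\int_{Y>0}m\,\partial_Y|W|\le B+\sqrt k\int_{Y>0}m+\frac1{\sqrt k}\int_{Y>0}|W||\nabla W|^2 .
\]
The lower half-plane is treated in the same way. Hence $k\int m\le2\sqrt k\,B+E_2$. Since $0\le s\le2k$, we have $|W|s\le\sqrt k\,|Y|s+2km$. The same bound holds for $W^\dagger$ with $m$ reflected. Thus
\begin{equation}\label{s2}
T\le C\sqrt k\,(D+B)+4E_2 .
\end{equation}

\emph{Step 3: a bound for $B$.} Since $G_0$ is even in $Y$ on $\supp\eta$, a direct computation from \eqref{L} gives $\cL_{G_0}W^\dagger=-H^\dagger$. On the real axis,
\[
\Theta_{G_0}(W,W^\dagger)(\partial_X)=|W|^2\pm\tfrac k2\,W\cdot W^\dagger\ge\tfrac12|W|^2 .
\]
Integrate \eqref{green} over the upper half-plane, and reflect the term that contains $H^\dagger$. This gives
\begin{equation}\label{s3}
B\le CR .
\end{equation}

\emph{Step 4: a bound for $E_1$.} Let $\Psi=\Psi_1+i\Psi_2\in W^{1,2}$ have bounded support. By \eqref{ibp} and the relation $\partial_X\Psi_2=2\Im\db\Psi-\partial_Y\Psi_1$,
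\[
\int_{Y>0}Y|\nabla\Psi|^2=4\int_{Y>0}Y|\db\Psi|^2+\int_\R\Psi_1(X,0)^2\,dX+4\int_{Y>0}\Psi_1\Im\db\Psi .
\]
By \eqref{CR} and symmetry, on each side of the ridge the operator $\cL_{G_0}$ becomes $\db$ after constant real-linear changes of the variable, the unknown and the equation. These changes and their inverses are uniformly bounded. The change of variable can be chosen to map the given half-plane onto the upper one. So the last identity yields
\[
E_1\le C\Big(\int|Y||H|^2+B+R\Big).
\]
By \eqref{slack} and \eqref{H}, $|H|^2\le C(ks+k^2|\nabla W|^2+|w|^2)$. Using \eqref{s3} and absorbing the term $k^2E_1$, we get
\begin{equation}\label{s4}
E_1\le C(R+kD+\delta^2).
\end{equation}

\emph{Step 5: a bound for $R$.} Let $V$ be a component of $W$ or $W^\dagger$. Let $\mathbf b$ be a vector field with $|\mathbf b|+|\nabla\mathbf b|\le C$ on one half of $\supp\eta$. We claim that
\begin{equation}\label{s5}
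\Big|\int_{\pm Y>0}V\,\mathbf b\cdot\nabla\gamma\Big|\le CT+C\sqrt k\,(D+E_1+\delta^2).
\end{equation}
Indeed, $e\cdot\nabla\gamma=-s$ and $|e_2|=\sqrt3/2$. So $\mathbf b\cdot\nabla\gamma=b_1s+b_2\gamma_X$, where $b_1$ and $b_2$ are bounded in $C^1$. The first term contributes at most $CT$. By \eqref{ibp} and \eqref{slack}, the second contributes at most
\[
\int_{\pm Y>0}|Y|\,|\nabla(b_2V)|\,|\nabla\gamma|\le C(E_1+\delta^2)^{1/2}(kD)^{1/2}.
\]
This proves \eqref{s5}, which covers the term $\eta[\gamma,\bar z_0]$ of $H$. For the remaining terms of $H$, we have $\int|V||w|\le\delta^2$ and
\[
\int|V||\nabla\gamma||\nabla W|\le(2kT)^{1/2}(E_2+E_3)^{1/2}.
\]
Consequently,
\begin{equation}\label{s6}
R\le C(T+E_2+E_3+\delta^2)+C\sqrt k\,(D+E_1).
\end{equation}

\emph{Step 6: conclusion.} For small $k_0$, \eqref{s1}--\eqref{s3} give
\[
T+E_2+E_3\le C\sqrt k\,(D+R)+C\delta^2.
\]
Insert this and \eqref{s4} into \eqref{s6}, and absorb $C\sqrt k\,R$. It follows that $R+T+E_1\le C(\sqrt k\,D+\delta^2)$. The integral to be estimated is a sum of integrals of the form \eqref{s5}, so the proof is complete.
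\end{proof}

\begin{rem}
The weight $a$ vanishes on the ridges, so $D$ does not control $\|\nabla\gamma\|_{L^2}^2$ linearly. Displacing a ridge by $\varepsilon$ makes the first quantity of order $k\varepsilon^2$ and the second of order $k^2\varepsilon$. An unweighted energy estimate would therefore leave an error that $D$ cannot absorb.
\end{rem}

\section{Lower Bounds for Solutions of the System}

\subsection{Comparison of two consecutive scales}
Define the dilations $Sz(\xi)=2^{-\nu}z(2\xi)$ and $SG(\xi)=\frac12G(2\xi)$. They fix $z_0$ and $G_0$. Let $m_0=\int d\chi\wedge\Theta_{G_0}(z_0,\zeta_0)$. This number tends to $2\pi$ as $k\to0$, so we may assume that $\pi\le m_0\le3\pi$. Set
\begin{align*}
\cF(z,G;\phi)&=\frac1{m_0}\int d\chi\wedge\Theta_G(z,R_\phi\zeta_0),\\
P(G;\phi)&=\frac1{m_0}\int\Pi^\phi\,d\chi\wedge d(G-G_0^\phi),\\
\Phi(z,G;\phi)&=\log\cF(z,G;\phi)-P(G;\phi).
\end{align*}
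By rotation invariance, for $A>0$ we have
\begin{equation}\label{cov}
\Phi(AR_{\phi'}z,G^{\phi'};\phi+\phi')=\log A+\Phi(z,G;\phi).
\end{equation}

\begin{lem}\label{lem:step}
There is an absolute constant $\delta_0>0$ with the following property. If \eqref{setting} holds and $\delta,|\phi|\le\delta_0$, then $|\Phi(z,G;0)|\le C\delta$ and
\[
\Big|\Phi(z,G;0)-\Phi(Sz,SG;\phi)-\frac1{m_0}\int\chi_0\,\mu\,s\Big|\le C\big(\sqrt k\,D+\delta^2+\phi^2\big).
\]
\end{lem}
\begin{proof}
We first take $\phi=0$ and omit it from the notation. For a Lipschitz function $b$,
\begin{equation}\label{parts}
\int b\,d\chi\wedge d\gamma=\int\gamma\,db\wedge d\chi .
\end{equation}
We also have the splitting
\begin{equation}\label{split}
\Theta_G(z,\zeta)=\Theta_{G_0}(z_0,\zeta)+\Theta_G(w,\zeta)+(z_0\cdot\zeta)\,d\gamma .
\end{equation}
These two formulas show that $\cF-1$ and $P$ are $O(\delta)$, both at $(z,G)$ and at $(Sz,SG)$. In particular, $\log\cF=\cF-1+O(\delta^2)$ at both.

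Next, $\cL_Gz=0$ and $\cL_G\zeta_0=i[\gamma,\bar\zeta_0]$. By homogeneity and \eqref{green},
\[
m_0\big(\cF(z,G)-\cF(Sz,SG)\big)=\int d\chi_0\wedge\Theta_G(z,\zeta_0)=\int\chi_0\;z\cdot[\gamma,\zeta_0].
\]
By \eqref{decomp}, $z_0\cdot[\gamma,\zeta_0]=[\gamma,\Pi]+\mu s$. By homogeneity again,
\[
\int\chi_0[\gamma,\Pi]=\int\Pi\,d\chi_0\wedge d\gamma=m_0\big(P(G)-P(SG)\big).
\]
The remaining term, $\int\chi_0\,w\cdot[\gamma,\zeta_0]$, is bounded by Lemma \ref{lem:ridge}. This proves the lemma for $\phi=0$.

For general $\phi$, it is enough to show that
\begin{equation}\label{frame}
|\cF(Sz,SG;\phi)-\cF(Sz,SG;0)|+|P(SG;\phi)-P(SG;0)|\le C|\phi|\big(|\phi|+\delta+\sqrt{kD}\big).
\end{equation}
We use \eqref{split} with $Sw$ and $S\gamma$ in place of $w$ and $\gamma$, and consider the three contributions in turn.

The functions $\cF(z_0,G_0;\phi)$ and $P(G_0;\phi)$ are even in $\phi$. This follows from the substitution $\xi\mapsto\bar\xi$, using \eqref{refl} and \eqref{decomp}. Up to an additive constant, each is the integral of a fixed bounded function against $v_\phi=R_\phi\zeta_0$ or $v_\phi=\Pi^\phi$. The second difference $v_\phi+v_{-\phi}-2v_0$ is $O(|\phi|)$ on the set
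\[
N_\phi=\{1\le r\le2,\ a\le2|\phi|\},
\]
and it is $O(\phi^2)$ on the rest of the annulus. So both functions differ from their values at $\phi=0$ by $O(\phi^2)$.

The terms containing $Sw$ contribute at most $C|\phi|\delta$, because $|R_\phi\zeta_0-\zeta_0|\le C|\phi|$.

The terms containing $S\gamma$ have the form \eqref{parts}, with $b=z_0\cdot(R_\phi\zeta_0-\zeta_0)$ or $b=\Pi^\phi-\Pi$. Here $|\nabla b|\le C$ on $N_\phi$, and $|\nabla b|\le C|\phi|$ elsewhere. So they contribute at most $C|\phi|\delta+C\int_{N_\phi}|S\gamma|$. Foliate each sector by chords parallel to $e$. On each chord that meets $\{2\le r\le4\}$, the maximum of $|\gamma|$ is at most $C$ times the integral of $|\gamma|+s$ along the chord. Such a chord lies in $\Omega$ and meets $2N_\phi$ in length at most $C|\phi|$. Hence
\[
\int_{N_\phi}|S\gamma|\le C|\phi|\int_\Omega\big(|\gamma|+s\big).
\]
Finally, $\int_\Omega s\le D/\varepsilon+Ck\varepsilon$ for every $\varepsilon>0$, so $\int_\Omega s\le C\sqrt{kD}$. This proves \eqref{frame}.
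\end{proof}

We also need to compare the deficits of one function $G$ in two orientations. Let $e^\phi=\nabla G_0^\phi/k$ and
\[
D_\phi(G)=\iint\chi_0\,a^\phi\,\big(k-e^\phi\cdot\nabla G\big)\,dt\,d\theta .
\]

\begin{lem}\label{lem:rot}
For all $\phi$ and $\phi'$, we have $D_\phi(G)\le4D_{\phi'}(G)+Ck|\phi-\phi'|^2$.
\end{lem}
\begin{proof}
Let $\varepsilon=2|\phi-\phi'|$. The set $\{a^\phi\le2\varepsilon\}$ contributes at most $Ck\varepsilon^2$. Outside it, $a^\phi\le2a^{\phi'}$ and $|e^\phi-e^{\phi'}|\le\varepsilon$. There the identity in \eqref{slack} gives
\[
k-e^\phi\cdot\nabla G\le2(k-e^{\phi'}\cdot\nabla G)+k\varepsilon^2.\qedhere
\]
\end{proof}

\subsection{Summation over the scales}

\begin{thm}[Sharp lower bound in the hodograph plane]\label{thm:low}
Let $0<k\le k_0$, and let $G$ be $k$-Lipschitz with $G(0)=0$. Let $z\in W^{1,2}_{\rm loc}(B_1)$ satisfy $\cL_Gz=0$, $z(0)=0$, and $\tau|\xi|^{9/8}\le|z(\xi)|\le1$ for some $\tau>0$. Then
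\begin{equation}\label{low}
|z(\xi)|\ge c(\tau)\,|\xi|^\nu\quad\text{in }B_1 .
\end{equation}
Moreover, one of the following holds:
\begin{itemize}
\item[(i)] $|z(\xi)|/|\xi|^\nu\to\infty$ as $\xi\to0$;
\item[(ii)] there are $A>0$ and angles $\phi_n$ such that $2^{n\nu}z(2^{-n}\,\cdot)-AR_{\phi_n}z_0\to0$ locally uniformly in $\C$.
\end{itemize}
\end{thm}
\begin{proof}
\emph{Step 1: normalization.} Fix a cut-off function $\eta_0\in C_c^\infty(B_1)$ equal to one on $B_{1/2}$. For $n\ge5$, let $z_n=S^{-n}(\eta_0z)$. For $n\in\mathbb Z$, let $G_{(n)}=S^{-n}G$. By (Q1), $|z|\le Cr^{1-k}$ near the origin, so $\|z_n\|_*<\infty$. The function $\cL_{G_{(n)}}z_n$ is supported in $\{2^{n-1}\le r\le2^n\}$ and bounded by $C2^{n(\nu-1)}$. Hence
\begin{equation}\label{sizes}
\|r\cL_{G_{(n)}}z_n\|_*\le C2^{n(\nu-3/2)},\qquad\|z_n\|_*\ge c\,\tau\,2^{n(\nu-9/8)},
\end{equation}
where the second bound comes from the hypothesis on $z$.

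Write $\ell(z_n)=A_ne^{3i\phi_n}$ with $A_n\ge0$, and let $\varepsilon_n=\tau^{-1}2^{-3n/8}$. Lemma \ref{lem:glob}, applied to $R_{-\phi_n}z_n$, gives $\|z_n\|_*\le CA_n+C2^{n(\nu-3/2)}$. So, as soon as $\varepsilon_n$ is below an absolute constant,
\begin{equation}\label{An}
A_n\ge c\,\tau\,2^{n(\nu-9/8)}.
\end{equation}
For such $n$, define
\[
\hat z_n=A_n^{-1}R_{-\phi_n}z_n,\qquad\hat G_n=G_{(n)}^{-\phi_n},
\]
\[
\delta_n=\|\hat z_n-z_0\|_*+\|\hat G_n-G_0\|_\circ,\qquad\cD_n=\cD(\hat G_n),\qquad D_n=D_{\phi_n}(G_{(n)}).
\]
Lemmas \ref{lem:gamma} and \ref{lem:glob}, together with \eqref{sizes} and \eqref{An}, give
\begin{equation}\label{deltan}
\delta_n^2\le C\big(k\cD_n+\varepsilon_n^2\big)\le C\big(k^2+\varepsilon_n^2\big).
\end{equation}

The maps $\hat z_n$ are quasiregular in $B_{16}$ and bounded in $L^2(B_{16})$. By (Q1) they are uniformly H\"older continuous on $\Omega$. So we can choose $k_0$, and then $n_0=n_0(\tau)$, such that for all $n\ge n_0$,
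\begin{equation}\label{sup}
|\hat z_n-z_0|\le\tfrac12\quad\text{on }\Omega,
\end{equation}
and $\delta_n$ and $\varepsilon_n$ are below any prescribed absolute constant.

For $n>n_0$, the relation $z_{n-1}=Sz_n$ gives
\[
(A_{n-1}/A_n)\,e^{3i(\phi_{n-1}-\phi_n)}=\ell(S\hat z_n)=1+O(\delta_n).
\]
The angle $\phi_n$ is defined modulo $2\pi/3$, and by Lemma \ref{lem:hom} the choice does not affect $\delta_n$, $\cD_n$ or $D_n$. We choose the angles successively so that
\begin{equation}\label{angles}
|\phi_n-\phi_{n-1}|\le C\delta_n .
\end{equation}

\emph{Step 2: comparison of the deficits.} Let $I=\{n_0+1,\dots,N\}$. The dyadic partition of unity gives
\[
\cD_n\le C\sum_{l\in\mathbb Z}2^{-|l-n|/2}D_{\phi_n}(G_{(l)}).
\]
We sum this over $n\in I$. Each deficit on the right is at most $Ck$, so the terms with $l\notin I$ add up to at most $C$. For $l\in I$, Lemma \ref{lem:rot} and \eqref{angles} give
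\[
D_{\phi_n}(G_{(l)})\le4D_l+Ck\,|l-n|\sum_{\min(l,n)<j\le\max(l,n)}\delta_j^2 .
\]
Therefore $\sum_I\cD_n\le C\sum_ID_n+Ck\sum_I\delta_n^2+C$. Use \eqref{deltan} and $\sum_I\varepsilon_n^2\le C$, and absorb the term $Ck^2\sum_I\cD_n$. This gives
\begin{equation}\label{sumD}
\sum_{n\in I}\cD_n\le C\sum_{n\in I}D_n+C .
\end{equation}

\emph{Step 3: almost monotonicity.} Let $\Phi_n=\Phi(z_n,G_{(n)};\phi_n)$. By \eqref{cov},
\[
\Phi_n=\log A_n+\Phi(\hat z_n,\hat G_n;0),\qquad
\Phi_{n-1}=\log A_n+\Phi(S\hat z_n,S\hat G_n;\phi_{n-1}-\phi_n).
\]
Apply Lemma \ref{lem:step} to $(\hat z_n,\hat G_n)$, for which $D\le C\cD_n$ and $\delta\le C\delta_n$. It gives $\Phi_n=\log A_n+O(\delta_n)$. Together with \eqref{decomp}, \eqref{deltan} and \eqref{angles}, it also gives
\begin{equation}\label{mono}
cD_n-C\sqrt k\,\cD_n-C\varepsilon_n^2\ \le\ \Phi_n-\Phi_{n-1}\ \le\ C\cD_n+C\varepsilon_n^2 .
\end{equation}
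Sum the first inequality over $I$ and use \eqref{sumD}. After decreasing $k_0$ one last time, we obtain
\begin{equation}\label{final}
\log A_N\ge\log A_{n_0}+c\sum_{n=n_0+1}^N\cD_n-C\quad\text{for all }N\ge n_0 .
\end{equation}

By \eqref{An} and \eqref{final}, $A_N\ge c(\tau)$. By \eqref{sup}, $|z_N|\ge A_N/4$ for $1\le r\le2$. This proves \eqref{low} for $|\xi|\le2^{-n_0}$. For larger $|\xi|$, it follows from the hypothesis.

If $\sum\cD_n=\infty$, then $A_N\to\infty$ by \eqref{final}, and (i) holds. Otherwise, $\delta_n\to0$ by \eqref{deltan}, and $\Phi_n$ converges by \eqref{mono}. Then $A_n$ tends to some $A\in(0,\infty)$, and $\|z_n-AR_{\phi_n}z_0\|_*\to0$. By (Q1) the convergence is locally uniform, so (ii) holds.
\end{proof}

\section{Optimal H\"older Estimates for the Hessian}
Let $K_0=(1+k_0)/(1-k_0)$, with $k_0$ as in Theorem \ref{thm:low}. We now return to the original variables.

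\subsection{The estimate at the critical exponent}

\begin{thm}[Sharp form of Nirenberg's theorem]\label{thm:main}
Let $1<K\le K_0$. Let $F$ satisfy \eqref{ell} with $\Lambda/\lambda=K$ and $F(0)=0$. Then every bounded viscosity solution of \eqref{pde} satisfies
\[
\|u\|_{C^{2,\alpha_K}(B_{1/2})}\le C\|u\|_{L^\infty(B_1)},
\]
where $C$ is an absolute constant. The exponent $\alpha_K$ cannot be replaced by a larger one.
\end{thm}
\begin{proof}
The last statement is Theorem \ref{thm:ex}.

Consider first a $\frac98$-quasiregular map $f$ on $B_1$, with $f(0)=0$ and $|f|\le1$. Assume that \eqref{forms} holds with $\xi=f$, for some $k$-Lipschitz $G$ with $G(0)=0$. We claim that there is an absolute constant $\sigma\in(0,1)$ such that
\begin{equation}\label{dich}
\text{either}\quad\sup_{B_\sigma}|f|\le\sigma,\qquad\text{or}\quad|f(z)|\le C|z|^{\alpha_K}\ \text{ in }B_1 .
\end{equation}
Write $f=h\circ q$ as in (Q2). The Schwarz lemma gives $|h(y)|\le|y|$ and $|h(y)|\le|h'(0)||y|+2|y|^2$. Thus
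\[
|f(z)|\le16|z|^{8/9},\qquad|f(z)|\le16\,|h'(0)|\,|z|^{8/9}+512\,|z|^{16/9}.
\]
Fix $\sigma$ with $512\,\sigma^{16/9}\le\sigma/2$. If $|h'(0)|\le\sigma/32$, the first alternative holds.

Otherwise, by Landau's theorem for bounded holomorphic functions, $h$ has an inverse branch on $B_{r_0}$ that fixes the origin, where $r_0>0$ is absolute. The map
\[
z(\xi)=q^{-1}\big(h^{-1}(r_0\xi)\big),\qquad\xi\in B_1,
\]
is quasiconformal and satisfies $f(z(\xi))=r_0\xi$. It solves the system $\cL_{\tilde G}z=0$ with $\tilde G=G(r_0\,\cdot)/r_0$. It also satisfies $\tau|\xi|^{9/8}\le|z(\xi)|\le1$ with $\tau=(r_0/16)^{9/8}$. In particular, its image contains $B_\tau$. Theorem \ref{thm:low} now gives $|f(z)|\le C|z|^{1/\nu}$ in $B_\tau$. Outside $B_\tau$ this bound follows from $|f|\le1$. This proves \eqref{dich}.

Now fix $z_*\in B_{1/2}$, and let
\[
f(z)=\xi\big(D^2u(z_*+z)-D^2u(z_*)\big),\qquad M(r)=\sup_{B_r}|f| .
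\]
Let $r\le1/4$ and $M(r)>0$. By Lemma \ref{lem:sys}, \eqref{dich} applies to $f(r\,\cdot)/M(r)$, with a translated and rescaled $G$. Apply it at $r=\sigma^j/4$ for $j=0,1,\dots$. As long as the first alternative holds, $M(\sigma r)\le\sigma M(r)$. At the first radius $r$ where it fails, $M(r')\le C(r'/r)^{\alpha_K}M(r)$ for all $r'\le r$. Since $\alpha_K<1$, in every case
\[
M(r)\le Cr^{\alpha_K}M(1/4)\quad\text{for }r\le1/4 .
\]
The trace part of the Hessian is a $k$-Lipschitz function of $\xi(D^2u)$, so it obeys the same bound. The theorem follows from \eqref{nir}.
\end{proof}

\begin{rem}
By scaling, Theorem \ref{thm:main} gives a Liouville theorem for $K\le K_0$: an entire solution with $u(z)=o(|z|^{2+\alpha_K})$ at infinity is a polynomial of degree at most two. The function $U$ shows that $o$ cannot be replaced by $O$.
\end{rem}

\subsection{Uniqueness of the extremal profile}

\begin{thm}[Blow-ups at the critical exponent]
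In the setting of Theorem \ref{thm:main}, let $z_*\in B_1$, and let $p_*$ be the second-order Taylor polynomial of $u$ at $z_*$. There is a number $b\ge0$ such that every limit point in $C^2_{\rm loc}(\R^2)$, as $r\to0$, of
\[
u_r(z)=r^{-2-\alpha_K}(u-p_*)(z_*+rz)
\]
has the form $b\,U(e^{-i\phi}z)$ for some angle $\phi$.
\end{thm}
\begin{proof}
Run the iteration of the previous proof at $z_*$, starting from a small radius. If the first alternative of \eqref{dich} always holds, or if $M$ vanishes at some radius, then $M(r)=O(r)$ and we take $b=0$. Otherwise, after a fixed rescaling, $f$ has a local inverse $z(\xi)$ to which Theorem \ref{thm:low} applies. In case (i) of that theorem, $f(z)=o(|z|^{\alpha_K})$, and again $b=0$.

In case (ii), let $u_r\to u_\infty$ along a sequence $r\to0$, and put $f_r=\xi(D^2u_r)$. Choose $n$ with $2^{-n}=\beta_rr^{\alpha_K}$ and $1\le\beta_r<2$. For fixed $y\in\C$ and small $r$,
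\[
2^{n\nu}z\big(2^{-n}f_r(y)/\beta_r\big)=\beta_r^{-\nu}\,y .
\]
Pass to a subsequence along which $\beta_r$ converges and $e^{i\phi_n}\to e^{i\phi}$. By (ii) and the homogeneity of $z_0$, the map $\xi(D^2u_\infty)$ is the inverse of $AR_\phi z_0$. By the proof of Theorem \ref{thm:ex}, the same is true for the function $A^{-\alpha_K}U(e^{-i\phi}\,\cdot)$. The Hessian of the difference of the two functions is therefore a multiple of the identity, and hence constant. Both functions vanish to second order at the origin, so they coincide.
\end{proof}

\end{document}
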